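\documentclass[a4paper,british]{amsart}
\usepackage{babel}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\coho}[2][*]{\mathrm{H}^{#1}(#2)}

\begin{document}

\title[Depth and associated primes]{Depth and associated primes in group
cohomology: the possible values}
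\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For every prime $p$ we determine which triples of integers occur as Duflot's
bound, the depth, and the least dimension of an associated prime of the
mod-$p$ cohomology ring of a finite group. Beyond the standard inequalities,
the only constraint is Green's theorem that the last two numbers agree if the
first two do. So Carlson's depth conjecture fails at every prime, and there
are $p$-groups of depth two whose associated primes all have arbitrarily large
dimension. We also exhibit a $2$-group whose cohomology ring is reduced and
equidimensional but not Cohen--Macaulay. No machine computations are used.
\end{abstract}

\maketitle

\section*{Introduction}
\noindent
Fix a prime $p$, set $k = \F_p$, and write $\coho{G}$ for the cohomology of a
finite group~$G$ with coefficients in~$k$. If $p$ divides $|G|$, let $z(G)$ be
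the $p$-rank of the centre of a Sylow $p$-subgroup, $\tau(G)$ the depth of
$\coho{G}$, and $\omega(G)$ the least dimension of $\coho{G}/\frakp$ for an
associated prime~$\frakp$. Then
\[
1 \leq z(G) \leq \tau(G) \leq \omega(G) \, ,
\]
where the second inequality is Duflot's theorem~\cite{Duflot} and the third is
standard commutative algebra. Our main result describes all the values that
these three numbers can take.

\begin{theorem}
\label{theorem:introMain}
Let $p$ be any prime. For positive integers $z$, $\tau$ and $\omega$ the
following conditions are equivalent:
\begin{enumerate}
\item
$(z,\tau,\omega) = (z(G),\tau(G),\omega(G))$ for some finite $p$-group~$G$.
\item
$(z,\tau,\omega) = (z(G),\tau(G),\omega(G))$ for some finite group~$G$ of
order divisible by~$p$.
\item
Either $z = \tau = \omega$, or $z < \tau \leq \omega$.
\end{enumerate}
\end{theorem}

\noindent
Carlson's depth conjecture~\cite{Carlson} asserts that $\tau(G) = \omega(G)$.
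An equivalent assertion is that the centralisers of the elementary abelian
subgroups of rank $\tau(G)+1$ never detect $\coho{G}$; see
Lemma~\ref{lemma:delta}. Green~\cite{Green} proved the conjecture for
$p$-groups with $\tau(G) = z(G)$, and Kuhn~\cite{Kuhn:Prim,Kuhn:Nil} extended
this work beyond $p$-groups. Schafer~\cite{Schafer:Gap} proved it when the
Krull dimension exceeds the depth by at most one. Recently Dai, Deng, Shi, Wu
and Yang~\cite{DaiEtAl} used machine computations to show that it fails for
group number 859 of order~128. Dai and Chao~\cite{DaiChao} found that this
group has triple $(1,2,3)$, and that its products with elementary abelian
groups have triples $(n+1,n+2,n+3)$. Direct powers of the group have a larger
gap $\omega - \tau$, but they still satisfy $\omega \leq 3\tau/2$. I know of
no earlier counterexample at an odd prime.

Theorem~\ref{theorem:introMain} shows that the conjecture fails at every
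prime, and that no function of $p$ and $\tau(G)$ bounds $\omega(G)$. It also
shows that Green's hypothesis is exactly the right one: once the depth exceeds
Duflot's bound, even by one, these two numbers place no upper bound on
$\omega(G)$.

The proof is completed in \S\ref{section:triples}. Most of the work goes into
Theorem~\ref{theorem:depthTwo}, which realises each triple $(1,2,\omega)$ with
$\omega \geq 2$ by an explicit subgroup of a wreath product. To bound its
depth from above we show that large depth would allow compatible classes on
centralisers to be glued together (Proposition~\ref{proposition:gluing}), and
we give classes of degree one which cannot be glued. To bound $\omega$ from
below we reduce its cochains to truncated Koszul complexes
(\S\ref{section:tensor}).
\medskip

\noindent
One might still hope for the conjecture to hold at the other extreme, where
$\omega(G)$ equals the Krull dimension. There it predicts that the cohomology
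ring is Cohen--Macaulay. The counterexamples of \cite{DaiEtAl,DaiChao} are not
of this kind, but the gluing argument disposes of this case as well. The
following is part of Theorem~\ref{theorem:unmixed}.

\begin{theorem}
\label{theorem:introUnmixed}
There is a group of order $2^{12}$ and $2$-rank $9$ whose mod-$2$ cohomology
ring is detected on the elementary abelian subgroups of rank~$9$, and has
depth~$7$.
\end{theorem}

\section{Associated primes and centralisers}
\label{section:centralisers}
\noindent
This section puts some known results into the form in which we need them.
Cohomology classes and ideals are always homogeneous. We use freely that
$\coho{G}$ is Noetherian, and that $\coho{H}$ is a finitely generated
$\coho{G}$-module for $H \leq G$ (see~\cite{Evens}).

For an elementary abelian $p$-subgroup $E \leq G$, let $\frakp_E$ be the prime
ideal of classes whose restriction to $E$ is nilpotent. The dimension of
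$\coho{G}/\frakp_E$ is the rank of~$E$. A class outside $\frakp_E$ restricts
to a non-zero-divisor in $\coho{E}$.

\begin{theorem}[Benson {\cite[Theorem~1.1]{Benson}}]
\label{theorem:Benson}
Let $\calH$ be a family of subgroups of a $p$-group~$G$. The radical of the
ideal $\sum_{H \in \calH} \Tr_H^G \coho{H}$ is $\bigcap_E \frakp_E$, where
$E$ runs over those elementary abelian subgroups for which $C_G(E)$ is not
conjugate to a subgroup of any member of~$\calH$.
\end{theorem}

\noindent
For the empty family this is Quillen's description of the
nilradical~\cite{Quillen:Spectrum}.

Given $0 \neq y \in \coho{G}$, put $\delta(y) = \dim \coho{G}/\Ann(y)$. Each
$\Ann(y)$ is contained in an associated prime, and so
$\omega(G) = \min_y \delta(y)$. Denote by $\calE(y)$ the set of elementary
abelian $p$-subgroups $E$ such that $\Res_{C_G(E)}(y) \neq 0$. The next lemma
goes back to Carlson~\cite{Carlson}; for its last part see also
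\cite{Poulsen,Schafer:Depth}.

\begin{lemma}
\label{lemma:delta}
Let $G \neq 1$ be a $p$-group and $0 \neq y \in \coho{G}$.
\begin{enumerate}
\item
\label{enum:restrict}
If $1 \neq H \leq G$ and $\Res_H(y) \neq 0$, then
$\delta(y) \geq \omega(H) \geq z(H)$.
\item
\label{enum:power}
If $x \in \frakp_E$ for all $E \in \calE(y)$, then $x^n y = 0$ for some~$n$.
\item
\label{enum:rank}
$\delta(y)$ is the greatest rank of a member of $\calE(y)$.
\item
\label{enum:detect}
The centralisers of the elementary abelian subgroups of rank $d$ detect
$\coho{G}$ if and only if $d \leq \omega(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ideal of $\coho{H}$ generated by $\Res_H(y)$ is a finitely generated
module over $\coho{G}/\Ann(y)$. Hence $\delta(y) \geq \delta(\Res_H y)$, which
gives~\eqref{enum:restrict}.

Let $\calH$ be the family of subgroups on which $y$ vanishes. By Frobenius
reciprocity, transfers from these subgroups annihilate~$y$. So
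Theorem~\ref{theorem:Benson} shows that the radical of $\Ann(y)$ contains
$\bigcap_{E \in \calE(y)} \frakp_E$. This proves~\eqref{enum:power}, and shows
that $\delta(y)$ is at most the greatest rank in $\calE(y)$. The reverse
inequality is \eqref{enum:restrict} with $H = C_G(E)$. Finally
\eqref{enum:rank} implies~\eqref{enum:detect}, since $\calE(y)$ is closed
under passage to subgroups.
\end{proof}

\noindent
Let $C$ be the greatest central elementary abelian subgroup of the
$p$-group~$G$. As $E$ and $EC$ have the same centraliser, for $d \geq z(G)$ it
suffices in~\eqref{enum:detect} to use subgroups containing~$C$. Thus
$\omega(G)$ is the detection number $\tau_{\calH}$ of~\cite{Green}.

The argument for the next lemma is that of Broto and Henn~\cite{BrotoHenn}, in
the form given in \cite[Lemma~1.2]{Green}.

\begin{lemma}
\label{lemma:BrotoHenn}
Let $E$ be a central elementary abelian $p$-subgroup of $G$, with
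multiplication map $\mu \colon G \times E \rightarrow G$. Let $I$ be a proper
ideal of $\coho{G}$ such that $\mu^*(I) \subseteq I \otimes \coho{E}$. If
$\zeta_1,\ldots,\zeta_j \in \coho{G}$ restrict to a regular sequence in
$\coho{E}$, then they form a regular sequence for $\coho{G}/I$.
\end{lemma}

\begin{proof}
Put $N = \coho{G}/I$. The algebra map $N \rightarrow N \otimes \coho{E}$
induced by $\mu^*$ is split by an algebra map, so $N$ is a direct summand of
$N \otimes \coho{E}$ as a module over $k[\zeta_1,\ldots,\zeta_j]$. Filter
$N \otimes \coho{E}$ by the degree in~$N$. On each subquotient $\zeta_i$ acts
as $1 \otimes \Res_E(\zeta_i)$, and so the subquotients are free modules.
Hence $N \otimes \coho{E}$ is free, and so is~$N$.
\end{proof}

\noindent
For $p$-groups the following is Green's theorem \cite[Theorem~0.1]{Green}. We
need it for all finite groups (compare \cite{Kuhn:Prim,Kuhn:Nil}), with $z$
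measured on a Sylow subgroup, and so we include a proof.

\begin{proposition}
\label{proposition:Green}
Let $G$ be a finite group of order divisible by $p$. If $\omega(G) > z(G)$
then $\tau(G) > z(G)$.
\end{proposition}

\begin{proof}
Let $S$ be a Sylow $p$-subgroup, $C$ its greatest central elementary abelian
subgroup, and $z = z(G)$. Let $\calE$ be the set of elementary abelian
subgroups of $S$ which have rank $z+1$ and contain~$C$. It is nonempty since
$\dim \coho{S} \geq \omega(G) > z$. Let $I$ be the kernel of the restriction
map
\[
\coho{S} \longrightarrow \prod_{E \in \calE} \coho{C_S(E)} \, .
\]
By Lemma~\ref{lemma:delta}, $I$ is the largest submodule of $\coho{S}$ of
dimension at most~$z$. Here it makes no difference whether we work over
$\coho{S}$ or over $\coho{G}$. The transfer splits $\coho{G}$ off $\coho{S}$
as an $\coho{G}$-module, and $I$ projects to zero in this summand because
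$\omega(G) > z$. So $\coho{G}$ is a direct summand of $\coho{S}/I$, and it is
enough to show that $\coho{S}/I$ has depth at least $z+1$.

By \cite[\S7]{Green} there is a class $\kappa \in \coho{S}$ of positive degree
which lies in no $\frakp_E$ with $E \in \calE$, and which satisfies
$\mu^*(\kappa) = \kappa \otimes 1$ for $\mu \colon S \times C \rightarrow S$:
namely the class $\kappa_1$ of a special polarised system of parameters. By
Lemma~\ref{lemma:BrotoHenn} it is a non-zero-divisor on each $\coho{C_S(E)}$,
and hence on $\coho{S}/I$. Each $C_S(E)$ contains~$C$, so
$\mu^*(I) \subseteq I \otimes \coho{C}$. Therefore
Lemma~\ref{lemma:BrotoHenn} applies to $C$ and the ideal $I + (\kappa)$. It
supplies $z$ further terms of a regular sequence.
\end{proof}

\section{Gluing cohomology classes}
\label{section:gluing}
\noindent
Sections of a sheaf extend across a closed subset along which the depth is at
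least two; this is the principle behind Hartshorne's connectedness
theorem~\cite{Hartshorne}. We shall use the following version for group
cohomology to obtain upper bounds on depth. For other links between depth and
limits over centralisers, see Notbohm~\cite{Notbohm}.

\begin{proposition}
\label{proposition:gluing}
Let $M_1,\ldots,M_l$ be proper normal subgroups of a $p$-group~$G$, such that
the centraliser of each noncentral element of order $p$ lies in some~$M_i$.
Let $y_i \in \coho[n]{M_i}$ be $G$-invariant classes such that $y_i$ and $y_j$
agree on $M_i \cap M_j$ for all $i,j$.

If $\tau(G) \geq z(G)+2$, then there is a class $y \in \coho[n]{G}$ such that
\[
\Res_{C_G(g)}(y) = \Res_{C_G(g)}(y_i)
\]
whenever $g$ is noncentral of order $p$ and $C_G(g) \leq M_i$.
\end{proposition}

\begin{proof}
Write $z = z(G)$ and $J = \sum_i \Tr_{M_i}^G \coho{M_i}$, and let $C$ be the
greatest central elementary abelian subgroup. By Theorem~\ref{theorem:Benson}
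the radical of $J$ is $\frakp_C$, so $\coho{G}/J$ has dimension~$z$.

For each $a \in J$ of even degree, choose an expression
$a = \sum_i \Tr_{M_i}^G(u_i)$ and set
$a^\sharp = \sum_i \Tr_{M_i}^G(u_i y_i)$. The Mackey formula and the
hypotheses on the $y_i$ give
\begin{equation}
\label{eqn:sharpRes}
\Res_{M_j}(a^\sharp) = \Res_{M_j}(a) \, y_j \quad \text{for all $j$.}
\end{equation}
If $b = \sum_j \Tr_{M_j}^G(v_j)$ is a second such class with its chosen
expression, then Frobenius reciprocity yields
\begin{equation}
\label{eqn:sharpSym}
b \, a^\sharp = \sum_j \Tr_{M_j}^G \bigl( v_j \Res_{M_j}(a) \, y_j \bigr)
= a \, b^\sharp \, .
\end{equation}

The associated primes of $\coho{G}$ have dimension at least $z+2$, so none of
them contains~$J$. By prime avoidance $J$ contains a non-zero-divisor~$a$. The
quotient $\coho{G}/(a)$ has depth at least $z+1$, so in the same way we find
$b \in J$ such that $a,b$ is a regular sequence. Squaring if necessary, we may
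take $a$ and $b$ of even degree. Now Eqn.~\eqref{eqn:sharpSym} implies that
$a^\sharp = ay$ for some $y \in \coho[n]{G}$. For any $e \in J$ of even degree
we have $a e^\sharp = e a^\sharp = aey$, and hence $e^\sharp = ey$. By
Eqn.~\eqref{eqn:sharpRes} it follows that
\begin{equation}
\label{eqn:killed}
\Res_{M_i}(e) \bigl( y_i - \Res_{M_i}(y) \bigr) = 0 \, .
\end{equation}
Let $g$ be noncentral of order $p$ with $C_G(g) \leq M_i$. The group
$E = \langle g, C \rangle$ has rank $z+1$, so we may choose
$e \in J$ outside $\frakp_E$. Since $E$ is central in $C_G(g)$,
Lemma~\ref{lemma:BrotoHenn} shows that $e$ restricts to a non-zero-divisor in
$\coho{C_G(g)}$. Restricting Eqn.~\eqref{eqn:killed} to $C_G(g)$ completes the
proof.
\end{proof}

\section{A family of $p$-groups}
\label{section:groups}
\noindent
We now define the groups which will realise the triples $(1,2,s+1)$, and study
their centralisers. The notation introduced here stays in force until the end
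of \S\ref{section:depthTwo}. Fix an integer $s \geq 1$ and a power $m$ of $p$
with $m \geq \max(s,2)$. Put $q = pm$.

\subsection{The construction}
Let $V$ be the additive group of $k[u]/(u^s)$, written multiplicatively, and
let $c \in V$ be the element $u^{s-1}$. Let an infinite cyclic group
$\langle \rho \rangle$ act on $V$, with $\rho$ acting as multiplication by
$1+u$. Then $c$ is fixed and $\rho^m$ acts trivially. Set
\[
P = \bigl( V \rtimes \langle \rho \rangle \bigr) \big/
\langle \rho^{pq} c^{-1} \rangle \, .
\]
So $V$ is a normal subgroup of $P$, the quotient $P/V$ is cyclic of
order~$pq$, and $\rho^m$ is central. Define
$\phi \colon P \rightarrow \Z/q$ by $\phi(V) = 0$ and $\phi(\rho) = 1$, and
let $A$ be its kernel.

\begin{lemma}
\label{lemma:P}
The group $P$ has the following properties.
\begin{enumerate}
\item
\label{enum:lift}
$\phi$ lifts to a homomorphism $P \rightarrow \Z/pq$.
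\item
\label{enum:B}
The subgroup $B = \{ h \in P \mid p\phi(h) = 0 \}$ is abelian.
\item
\label{enum:Omega}
$V = \{ h \in P \mid h^p = 1 \}$.
\item
\label{enum:fixed}
If $\phi(h) = 1$ then $C_V(h) = \langle c \rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $P \rightarrow P/V$ is a lift of $\phi$, and
$B = \langle V, \rho^m \rangle$. If $h^p = 1$ then $h = v\rho^{qj}$ for some
$v \in V$ and $j \in \Z$. Then $h^p = c^j$, so $p$ divides $j$ and $h \in V$.
Finally, if $\phi(h) = 1$ then $h$ acts on $V$ as multiplication by $1+u$.
\end{proof}

\noindent
Let $Q = \langle \sigma \rangle$ be cyclic of order $q$, and put
$t = \sigma^m$. Form the wreath product $W = P^q \rtimes Q$, where the
coordinates are indexed by $\Z/q$ and
$(\sigma h \sigma^{-1})_i = h_{i-1}$. Applying $\phi$ in each coordinate gives
a surjection $\phi \colon P^q \rightarrow (\Z/q)^q$.

\begin{definition}
\label{definition:G}
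Set
\[
\Lambda = \Bigl\{ \lambda \in (\Z/q)^q \Bigm|
\sum_{i \equiv j \bmod m} \lambda_i = 0 \text{ for each $j \in \Z/m$} \Bigr\}
\, , \qquad M = \phi^{-1}(\Lambda) \leq P^q \, .
\]
Then $M$ is normal in $W$, and we define $G = M \rtimes Q$.
\end{definition}

\noindent
Let $\bar{G} = G/A^q = \Lambda \rtimes Q$. As a $Q$-module $\Lambda$ is
generated by $e_m - e_0$, where the $e_i$ are the standard basis vectors. So
$\bar{G}$ is generated by two elements. Define maps
$\alpha, \psi \colon \bar{G} \rightarrow \F_p$ by
\[
\alpha(\lambda \sigma^j) = j \, , \qquad
\psi(\lambda \sigma^j) = \sum_{i=0}^{q-1} \lfloor i/m \rfloor \, \lambda_i \, .
\]
Shifting $\lambda$ by one place changes the last sum modulo $p$ by
$\sum_{i \equiv -1 \bmod m} \lambda_i = 0$. So both maps are homomorphisms. As
$\psi(e_m - e_0) = 1$, the map
$\pi = (\alpha,\psi) \colon \bar{G} \rightarrow \F_p^2$ is surjective, and its
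kernel is therefore the Frattini subgroup of~$\bar{G}$. We also regard
$\alpha$ and $\pi$ as homomorphisms defined on~$G$.

\subsection{Centralisers}

\begin{lemma}
\label{lemma:proper}
If $g \in G$ has order $p$ and $\pi(C_G(g)) = \F_p^2$, then $g$ is a power of
the central element $(c,\ldots,c)$. In particular $z(G) = 1$.
\end{lemma}

\begin{proof}
The hypothesis means that $C_G(g)$ maps onto $\bar{G}$, so the image of $g$ is
central in~$\bar{G}$. Since $q > 2$, the element $t$ does not fix $e_m - e_0$.
So $Q$ acts faithfully on~$\Lambda$, and it follows that $g \in M$. By
Lemma~\ref{lemma:P}\,\eqref{enum:Omega} each coordinate $g_i$ lies in~$V$. For
each $i$ there is an $h \in C_M(g)$ with $\phi(h_i) = 1$, whence
$g_i \in \langle c \rangle$ by Lemma~\ref{lemma:P}\,\eqref{enum:fixed}. So $g$
is central in~$M$. It commutes with some element of $M\sigma$, hence with
$\sigma$, and so all its coordinates are equal.
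\end{proof}

\begin{lemma}
\label{lemma:smallRank}
If $g \in G$ and $\alpha(g) \neq 0$, then $C_G(g)$ has $p$-rank at most $s+1$.
\end{lemma}

\begin{proof}
Conjugation by $g$ permutes the factors of $P^q$ transitively. So projection
to one coordinate embeds $C_M(g)$ in $P$, which has $p$-rank~$s$. The quotient
$C_G(g)/C_M(g)$ is cyclic.
\end{proof}

\begin{lemma}
\label{lemma:largeCentre}
We have $z(M) \geq s+1$. Also $z(C_G(g)) \geq s+1$ for each
$g \in G \setminus M$ of order~$p$.
\end{lemma}

\begin{proof}
The centre of $M$ contains $\langle c \rangle^q$, and $q \geq s+1$.

Replacing $g$ by a power, we may assume that $g = ht$ with $h \in M$. The
equation $g^p = 1$ says that the ordered product of the coordinates of $h$
round each cycle of $t$ is trivial. Hence $g$ is conjugate to $t$ in~$W$. As
$M$ is normal in $W$,
\[
C_M(g) \cong C_M(t) =
\{ f \in P^q \mid \text{$f_{i+m} = f_i$ and $p\phi(f_i) = 0$ for all $i$} \}
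\cong B^m \, .
\]
So $C_M(g)$ is abelian, and its elements of order dividing $p$ form an
elementary abelian group $U$ of rank~$sm$. The group $C_G(g)$ acts on $U$
through $C_G(g)/\langle g \rangle C_M(g)$, which is cyclic of order
dividing~$m$. The Jordan blocks of a generator have size at most~$m$, so the
subgroup of fixed points has rank at least~$s$. This subgroup and $g$ generate
a central elementary abelian subgroup of $C_G(g)$ of rank at least $s+1$.
\end{proof}

\section{Tensor powers of complexes}
\label{section:tensor}
\noindent
Let $x$ be a generator of $\coho[2]{Q}$, and write $x$ for its inflation to
$G$ too. The purpose of this section is to prove the following result.

\begin{proposition}
\label{proposition:xRegular}
Multiplication by $x$ is injective on the kernel of the restriction map
$\coho{G} \rightarrow \coho{M}$.
\end{proposition}

\noindent
For the full wreath product $W$ the corresponding statement follows from
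Nakaoka's theorem. We adapt the usual proof of that theorem by tensor powers
of a resolution (see \cite[\S5.3]{Evens}). The additional task is to keep
track of the action of $P/A$.

All complexes will be chain complexes concentrated in nonnegative degrees, and
unadorned tensor products are over~$k$.

\begin{definition}
A complex $X$ of $kQ$-modules is \emph{admissible} if multiplication by $x$ is
injective on the kernel of the restriction map
$\Ext^*_{kQ}(X,k) \rightarrow \Ext^*_k(X,k)$.
\end{definition}

\begin{lemma}
\label{lemma:admissible}
Let $X$ be a complex of $kQ$-modules. Each of the following conditions implies
that $X$ is admissible.
\begin{enumerate}
\item
\label{enum:sum}
$X$ is a direct sum of admissible complexes.
\item
\label{enum:oneDegree}
$X$ has nonzero homology in at most one degree.
\item
\label{enum:induced}
$X$ is induced from the trivial subgroup.
\item
\label{enum:retract}
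There are chain maps $X \rightarrow X' \rightarrow X$ over $kQ$ such that $X'$
is admissible and the composite is a quasi-isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
Admissibility is invariant under quasi-isomorphisms and shifts. Case
\eqref{enum:sum} holds because $\Ext$ turns sums into products. In case
\eqref{enum:oneDegree} we may assume that $X$ is a module placed in degree
zero. The kernel of restriction is then $\Ext^{>0}_{kQ}(X,k)$, on which $x$
acts injectively by the periodicity of the cohomology of a cyclic group. An
induced complex is quasi-isomorphic to its homology, so case
\eqref{enum:induced} follows from the first two. In case \eqref{enum:retract}
the second map induces an injection
$\Ext^*_{kQ}(X,k) \rightarrow \Ext^*_{kQ}(X',k)$ which is compatible with $x$
and with restriction.
\end{proof}

\noindent
Write $R = k[P/A] = k[v]/(v^q)$, where $v = \rho - 1$. Let $D_\ell$ be the
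complex
\[
R \xrightarrow{\; v^\ell \;} R
\]
in degrees $1$ and $0$. Let $\tilde{F}$ be the bar resolution of $k$ over
$kP$, and set $F = k \otimes_{kA} \tilde{F}$. This is a complex of free
$R$-modules with homology $\mathrm{H}_*(A,k)$.

\begin{lemma}
\label{lemma:retract}
There is a direct sum $F'$ of shifts of complexes $D_\ell$ with
$1 \leq \ell \leq m$, together with $R$-linear chain maps
$F \rightarrow F' \rightarrow F$ whose composite is homotopic to the identity.
\end{lemma}

\begin{proof}
The complex $D_1$ has homology $k$ in degrees $0$ and~$1$. So in the derived
category of $R$ there is a triangle
\[
k[1] \longrightarrow D_1 \xrightarrow{\; \varepsilon \;} k
\xrightarrow{\; \xi \;} k[2]
\]
with $\xi \in \coho[2]{P/A}$. The morphisms $F \rightarrow k[2]$ form the
group $\coho[2]{P}$, and the composite of $\xi$ with the augmentation
$F \rightarrow k$ is the inflation of~$\xi$. Now $\coho[2]{\Z/q}$ is spanned
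by the class of the extension $\Z/pq \rightarrow \Z/q$, so this inflation is
zero by Lemma~\ref{lemma:P}\,\eqref{enum:lift}. As $F$ is a complex of free
modules, there is thus an $R$-linear chain map $\theta \colon F \rightarrow
D_1$ such that $\varepsilon\theta$ is the augmentation. Let $P/A$ act
diagonally on tensor products, and let $\Delta$ be induced by the
Alexander--Whitney diagonal. Then the composite
\[
F \xrightarrow{\; \Delta \;} F \otimes F
\xrightarrow{\; 1 \otimes \theta \;} F \otimes D_1
\xrightarrow{\; 1 \otimes \varepsilon \;} F
\]
is the identity. It remains to show that $F \otimes D_1$ is homotopy
equivalent to a complex $F'$ of the stated form.

Let $\tilde{R} = k[\rho^{\pm 1}]$ be the group algebra of the infinite cyclic
group, and let $\tilde{D}$ be the free resolution
$\rho - 1 \colon \tilde{R} \rightarrow \tilde{R}$ of~$k$. With the diagonal
action, $F \otimes \tilde{D}$ is a complex of free $\tilde{R}$-modules with
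homology $\mathrm{H}_*(A,k)$. As $\rho^q$ acts trivially on $F$, we have
\[
R \otimes_{\tilde{R}} (F \otimes \tilde{D}) \cong F \otimes D_1 \, .
\]
Since $\tilde{R}$ is a principal ideal domain, $F \otimes \tilde{D}$ is
homotopy equivalent to the direct sum of shifted free resolutions of its
homology modules. These modules are finite-dimensional, and they are killed by
$(\rho-1)^m = \rho^m - 1$ because $\rho^m$ is central in~$P$. So they are
direct sums of modules $\tilde{R}/(\rho-1)^\ell$ with $1 \leq \ell \leq m$.
Applying $R \otimes_{\tilde{R}} -$ to the two-term resolution of such a module
gives~$D_\ell$.
\end{proof}

\noindent
Give $D_\ell$ a second grading, by \emph{weight}: the element $v^a$ has weight
$a$ in degree~$0$, and weight $a + \ell$ in degree~$1$. The differential
preserves weight. So the complex
\[
L_\ell = D_\ell \otimes_R \cdots \otimes_R D_\ell \qquad \text{($p$ factors)}
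\]
is the direct sum, as a complex of vector spaces, of its weight components.

\begin{lemma}
\label{lemma:Koszul}
If $1 \leq \ell \leq m$, then each weight component of $L_\ell$ has nonzero
homology in at most one degree.
\end{lemma}

\begin{proof}
$L_\ell$ is the Koszul complex $R \otimes \bigwedge^* k^p$ with differential
$v^\ell \otimes \partial$, where $\partial$ is contraction with the linear
form $(1,\ldots,1)$. This form is nonzero, so the complex
$(\bigwedge^* k^p, \partial)$ is exact. The component of weight $w \geq 0$ is
isomorphic to the segment of this exact complex consisting of the
$\bigwedge^i k^p$ with
\[
0 \leq i \leq p \quad \text{and} \quad 0 \leq w - i\ell < q \, .
\]
If $w < q$ the segment contains $i = 0$. If $w \geq q$ then
$w - p\ell \geq 0$, so the segment is empty or contains $i = p$. Thus a
nonempty segment arises by cutting the exact complex at one place at most, and
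it has homology only at that place.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:xRegular}]
If $Y$ is a complex of $R$-modules, then $(\Z/q)^q \rtimes Q$ acts on
$Y^{\otimes q}$, with $Q$ permuting the factors according to the usual sign
rule. So
\[
T(Y) = k \otimes_{k\Lambda} Y^{\otimes q}
\]
is a complex of $kQ$-modules, functorial in~$Y$. The $q$th tensor power of a
homotopy equivalence over $R$ is a homotopy equivalence over $R^{\otimes q}$.
Hence $T$ takes homotopy equivalences to quasi-isomorphisms.

The complex $\tilde{F}^{\otimes q}$ is a resolution of $k$ by $kG$-modules
which are free over $kM$, and $k \otimes_{kM} \tilde{F}^{\otimes q} = T(F)$.
Tensoring it with a free $kQ$-resolution of $k$ gives a free $kG$-resolution.
Therefore
\[
\coho{G} \cong \Ext^*_{kQ}(T(F),k) \quad \text{and} \quad
\coho{M} \cong \Ext^*_k(T(F),k) \, ,
\]
compatibly with restriction and with the action of~$x$. So we have to show
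that $T(F)$ is admissible. By Lemmas \ref{lemma:retract} and
\ref{lemma:admissible}\,\eqref{enum:retract} it suffices to treat $T(F')$.

Write $F' = \bigoplus_{b \in \calB} F_b$, where $F_b$ is a shift of
$D_{\ell(b)}$ and $1 \leq \ell(b) \leq m$. By the definition of $\Lambda$ we
have $k \otimes_{k\Lambda} R^{\otimes q} = R^{\otimes m}$, where two tensor
factors are identified if their indices are congruent modulo~$m$. So $T(F')$
is the direct sum, over all functions $f \colon \Z/q \rightarrow \calB$, of
the complexes
\[
T_f \cong \bigotimes_{j=0}^{m-1}
\bigl( F_{f(j)} \otimes_R F_{f(j+m)} \otimes_R \cdots \otimes_R
F_{f(j+(p-1)m)} \bigr) \, .
\]
The group $Q$ permutes the $T_f$ by shifting~$f$. The sum of the $T_f$ over a
free orbit is an induced complex, and so is admissible.

Every other $f$ is fixed by $t$, because $\langle t \rangle$ is the only
subgroup of order $p$ in~$Q$. For such $f$ the complex $T_f$ is isomorphic to
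a shift of $\bigotimes_j L_{\ell(f(j))}$. Decompose it as
$\bigoplus_w T_{f,w}$, where $w = (w_j)_{j \in \Z/m}$ records the weights in
the $m$ factors. By Lemma~\ref{lemma:Koszul} and the K\"unneth theorem, each
$T_{f,w}$ has nonzero homology in at most one degree. The element $\sigma$
maps $T_{f,w}$ isomorphically onto the summand obtained by shifting both $f$
and~$w$. So the sum of the $T_{f,w}$ over a $Q$-orbit of pairs $(f,w)$ is a
complex of $kQ$-modules with nonzero homology in at most one degree. By
Lemma~\ref{lemma:admissible} we conclude that $T(F')$ is admissible.
\end{proof}

\section{Groups of depth two}
\label{section:depthTwo}
\noindent
We can now compute all three invariants of the groups constructed in
\S\ref{section:groups}.

\begin{theorem}
\label{theorem:depthTwo}
Let $p$ be a prime and $s \geq 1$. The $p$-group $G$ of
Definition~\ref{definition:G} satisfies
\[
z(G) = 1 \, , \qquad \tau(G) = 2 \, , \qquad \omega(G) = s+1 \, .
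\]
\end{theorem}

\begin{proof}
The first equality is in Lemma~\ref{lemma:proper}.

$\omega(G) \geq s+1$:
Let $0 \neq y \in \coho{G}$. If $\Res_M(y) \neq 0$, then
$\delta(y) \geq s+1$ by Lemmas \ref{lemma:delta}\,\eqref{enum:restrict}
and~\ref{lemma:largeCentre}. If $\Res_M(y) = 0$, then $x^n y \neq 0$ for all
$n$ by Proposition~\ref{proposition:xRegular}. By
Lemma~\ref{lemma:delta}\,\eqref{enum:power} there is an $E \in \calE(y)$ with
$x \notin \frakp_E$. As $x$ vanishes on $M$, we may pick
$g \in E \setminus M$. Then $y$ has nonzero restriction to
$C_G(g) \geq C_G(E)$, and again Lemmas
\ref{lemma:delta}\,\eqref{enum:restrict} and~\ref{lemma:largeCentre} give
$\delta(y) \geq s+1$.

$\omega(G) \leq s+1$:
View $\alpha$ as a class in $\coho[1]{G}$. Each $E \in \calE(\alpha)$ is
centralised by some $g$ with $\alpha(g) \neq 0$, and so has rank at most $s+1$
by Lemma~\ref{lemma:smallRank}. Hence $\delta(\alpha) \leq s+1$ by
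Lemma~\ref{lemma:delta}\,\eqref{enum:rank}.

$\tau(G) = 2$:
Since $\omega(G) > 1$, Proposition~\ref{proposition:Green} gives
$\tau(G) \geq 2$. Suppose that $\tau(G) \geq 3$. Let $M_0,\ldots,M_p$ be the
preimages under $\pi \colon G \rightarrow \F_p^2$ of the $p+1$ lines. Number
them so that $M_0$, $M_1$ and $M_2$ correspond to the three distinct lines
spanned by $(1,-1)$, $(1,0)$ and $(0,1)$ respectively. By
Lemma~\ref{lemma:proper} the centraliser of each noncentral element of order
$p$ lies in some~$M_i$. Set $y_0 = \Res_{M_0}(\alpha)$, and $y_i = 0$ for
$i > 0$. These classes are $G$-invariant, and they vanish on $\ker \pi$, which
is the intersection of any two distinct~$M_i$. So
Proposition~\ref{proposition:gluing} provides a class $y \in \coho[1]{G}$,
that is, a homomorphism $y \colon G \rightarrow \F_p$.

The element $(c,1,\ldots,1)$ is noncentral of order~$p$. Its centraliser
contains $M$, and so lies in~$M_2$. Therefore $y(M) = 0$. The centraliser of
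the noncentral element $t$ contains $\sigma$, and so lies in~$M_1$. Therefore
$y(\sigma) = 0$, and it follows that $y = 0$.

Now define $f \in P^q$ by $f_i = \rho$ for $0 \leq i < m$ and $f_i = 1$
otherwise, and put $\sigma' = f \sigma f^{-1}$. Then $\sigma' = h\sigma$ with
$h_0 = \rho$, $h_m = \rho^{-1}$ and all other coordinates of $h$ trivial. So
$\sigma' \in G$ and $\pi(\sigma') = (1,-1)$. The element $(\sigma')^m$ has
order $p$ and lies outside $M$, so it is noncentral. Its centraliser contains
$\sigma'$, and so lies in~$M_0$. Therefore
$y(\sigma') = \alpha(\sigma') = 1$, which is a contradiction.
\end{proof}

\section{The possible triples}
\label{section:triples}
\noindent
The remaining triples are reached from those of
Theorem~\ref{theorem:depthTwo} by two standard constructions.

\begin{lemma}
\label{lemma:operations}
Let $H \neq 1$ be a $p$-group with triple
$(z(H),\tau(H),\omega(H)) = (z,\tau,\omega)$. Then $H \times \Z/p$ has triple
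$(z+1,\tau+1,\omega+1)$, and $H \wr \Z/p$ has triple $(z,\tau+1,\omega+1)$.
\end{lemma}

\begin{proof}
The statements about centres are clear. The ring $\coho{H \times \Z/p}$ is
free of finite rank over a polynomial ring in one variable over $\coho{H}$,
and so has depth $\tau+1$. That $\coho{H \wr \Z/p}$ has depth $\tau+1$ is the
theorem of Carlson and Henn~\cite{CarlsonHenn}.

For nontrivial $p$-groups we have
$\omega(H_1 \times H_2) = \omega(H_1) + \omega(H_2)$. Indeed, a product of
detecting families is a detecting family, so
Lemma~\ref{lemma:delta}\,\eqref{enum:detect} gives one inequality. The other
follows from $\delta(y_1 \otimes y_2) = \delta(y_1) + \delta(y_2)$. In
particular $\omega(H \times \Z/p) = \omega+1$ and
$\omega(H^p) = p\omega \geq \omega+1$.

The subgroups $H^p$ and $H \times \Z/p$ detect the cohomology of
$H \wr \Z/p$, by \cite[Proposition~3.1]{Quillen:Adams}. So
$\omega(H \wr \Z/p) \geq \omega+1$ by
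Lemma~\ref{lemma:delta}\,\eqref{enum:restrict}. For the converse we use
Nakaoka's isomorphism of algebras \cite[\S5.3]{Evens}
\[
\coho{H \wr \Z/p} \cong \coho{\Z/p, \coho{H}^{\otimes p}} \, .
\]
Let $I \subseteq \coho{H}$ be the ideal generated by a class $y$ with
$\delta(y) = \omega$. Its Poincar\'e series $f(X)$ has a pole of order
$\omega$ at $X = 1$. The ideal $I^{\otimes p}$ is a direct summand of
$\coho{H}^{\otimes p}$ as a module for $\Z/p$. It is the sum of a free module
and of one trivial module $k b^{\otimes p}$ for each element $b$ of a basis
of~$I$. So $\coho[>0]{\Z/p, I^{\otimes p}}$ is a nonzero ideal of
$\coho{H \wr \Z/p}$ with Poincar\'e series $f(X^p) X/(1-X)$. It therefore has
dimension $\omega+1$ as a module, and each nonzero class in it has
$\delta \leq \omega+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:introMain}]
Clearly (1) implies (2). The inequalities $z(G) \leq \tau(G) \leq \omega(G)$
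and Proposition~\ref{proposition:Green} show that (2) implies~(3).

Assume (3). If $z = \tau = \omega$, take $G = (\Z/p)^z$. If
$z < \tau \leq \omega$, begin with the group of
Theorem~\ref{theorem:depthTwo} for $s = \omega - \tau + 1$, whose triple is
$(1, 2, \omega - \tau + 2)$. Form the wreath product with $\Z/p$ a total of
$\tau - z - 1$ times. By Lemma~\ref{lemma:operations} the resulting group has
triple $(1, \tau - z + 1, \omega - z + 1)$, and its direct product with
$(\Z/p)^{z-1}$ has triple $(z,\tau,\omega)$.
\end{proof}

\section{An equidimensional example}
\label{section:example}
\noindent
In this section $p = 2$, and the notation of \S\ref{section:groups} is no
longer in use. Let $K$ be the group of order $64$ generated by involutions
$a_1,a_2,a_3$ whose commutators $c_{ij} = [a_i,a_j]$ form a basis of a central
elementary abelian subgroup $Z$ of rank three. Let
$x_1,x_2,x_3 \in \coho[1]{K}$ be dual to the generators, and set
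\[
K_i = \ker x_i \cong D_8 \times (\Z/2)^2 \, , \qquad
U_i = \langle a_i \rangle \times Z \cong (\Z/2)^4 \, .
\]
The square of $a_1^{e_1} a_2^{e_2} a_3^{e_3}$ is
$\prod_{i<j} c_{ij}^{e_i e_j}$. So each involution outside $Z$ lies in some
$U_i$, and then its centraliser is~$U_i$. The centre of $K$ is~$Z$.

The spectral sequence of the central extension
$Z \rightarrow K \rightarrow K/Z$ has
\begin{equation}
\label{eqn:LHS}
E_2 = k[x_1,x_2,x_3] \otimes k[\gamma_{12},\gamma_{13},\gamma_{23}] \, ,
\qquad d_2(\gamma_{ij}) = x_i x_j \, ,
\end{equation}
where the $\gamma_{ij} \in \coho[1]{Z}$ are dual to the $c_{ij}$.

\begin{lemma}
\label{lemma:K}
The subgroups $U_1,U_2,U_3$ detect $\coho{K}$.
\end{lemma}

\begin{proof}
Each $\gamma_{ij}^2$ is a permanent cycle, since it is the restriction of a
class inflated from a dihedral quotient of order~$8$. We have
$E_3 = N_* \otimes k[\gamma_{12}^2,\gamma_{13}^2,\gamma_{23}^2]$, where $N_*$
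is the Koszul homology of the sequence $x_1x_2$, $x_1x_3$, $x_2x_3$ in
$S = k[x_1,x_2,x_3]$, and $N_j$ lies in row~$j$. The ring $N_0$ is reduced of
dimension one, so it is Cohen--Macaulay. As the three quadrics generate an
ideal of height two, $N_j = 0$ for $j \geq 2$, and
$N_1 \cong \Ext^2_S(N_0,S)$ is the canonical module of $N_0$ (see
\cite[\S\S1.6 and~3.3]{BrunsHerzog}). So $N_1$ is Cohen--Macaulay of dimension
one too.

The algebra $E_3$ is generated by the $\gamma_{ij}^2$ and by rows $0$ and~$1$,
whence $E_3 = E_\infty$. It is a free module over the polynomial algebra on
$x_1+x_2+x_3$ and the three $\gamma_{ij}^2$. So $\tau(K) = 4$, and the result
follows from Lemma~\ref{lemma:delta}\,\eqref{enum:detect}.
\end{proof}

\noindent
For $1 \leq i \leq 3$ let $V_i$ be the permutation module $k[K/K_i]$, and set
$V = V_1 \times V_2 \times V_3$.

\begin{theorem}
\label{theorem:unmixed}
The group $G = V \rtimes K$ has order $2^{12}$ and $2$-rank~$9$. Its
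cohomology ring is detected on the elementary abelian subgroups of rank~$9$,
and so is reduced and equidimensional. Moreover
$(z(G),\tau(G),\omega(G)) = (6,7,9)$.
\end{theorem}

\begin{proof}
The centre of $G$ is $V^K \times Z$, which has rank~$6$. Each elementary
abelian subgroup lies in one of the groups
$V \rtimes U_i \cong D_8 \times (\Z/2)^7$, so $G$ has $2$-rank~$9$.

The tensor product of six copies of the minimal resolution for $\Z/2$ is a
minimal resolution for $V$, and $K$ acts on it by permuting the factors. This
gives isomorphisms $\coho{V \rtimes L} \cong \coho{L, \coho{V}}$ for
$L \leq K$ which are compatible with restriction. The group $K$ permutes the
monomials in $\coho{V}$, and each stabiliser $H$ is an intersection of some of
the~$K_i$. So $H$ is $K$, or one of the $K_i$, or a subgroup of one of
the~$U_i$. In each case the groups $H \cap U_i$ detect $\coho{H}$: for $K$
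this is Lemma~\ref{lemma:K}, and for $K_i$ it holds because $\coho{D_8}$ is
detected on the two four-groups. By Shapiro's lemma, the groups
$V \rtimes U_i$ therefore detect $\coho{G}$. The cohomology of each of these
is in turn detected on two elementary abelian subgroups of rank~$9$. So
$\omega(G) = 9$, and $\tau(G) \geq 7$ by
Proposition~\ref{proposition:Green}.

Suppose that $\tau(G) \geq 8$. We apply
Proposition~\ref{proposition:gluing} to the subgroups $M_i = V \rtimes K_i$.
Let $g \in G$ be a noncentral involution. If the image of $g$ in $K$ lies in
$U_i \setminus Z$, then $C_G(g) \leq V \rtimes U_i \leq M_j$ for both
$j \neq i$. Otherwise $g \in V \times Z$, and for some $i$ the component of
$g$ in $V_i$ is not fixed by~$K$. In that case $C_G(g) \leq M_i$.

We have
\[
K_2 = \langle a_1,a_3 \rangle \times \langle c_{12} \rangle \times
\langle c_{23} \rangle \, , \qquad
K_3 = \langle a_1,a_2 \rangle \times \langle c_{13} \rangle \times
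\langle c_{23} \rangle \, .
\]
For $i = 2,3$ let $\beta_i \in \coho[1]{K_i}$ be the projection onto the last
factor, and set $y_i = x_1 \beta_i \in \coho[2]{K_i}$. Set $y_1 = 0$.
Conjugation by $a_2$ sends $\beta_2$ to $\beta_2 + x_3$, and $x_1x_3 = 0$ in
$\coho{K}$. So $y_2$ is $K$-invariant, and by symmetry so is~$y_3$. The
classes $y_2$ and $y_3$ agree on $K_2 \cap K_3 = U_1$, and $y_i$ vanishes on
$K_1 \cap K_i$ because $x_1$ does. So the inflations of the $y_i$ to the $M_i$
satisfy the hypotheses of Proposition~\ref{proposition:gluing}.

Let $y$ be the restriction to $K$ of the resulting class in $\coho[2]{G}$.
Since $U_i \leq C_G(a_i)$, the class $y$ restricts to $x_1\beta_2$ on $U_1$,
and to zero on $U_2$ and~$U_3$. In particular it vanishes on $Z$, and so it
determines an element $\sum_i x_i \otimes \lambda_i$ of
$E_\infty^{1,1} \subseteq E_2^{1,1}$ in the spectral
sequence~\eqref{eqn:LHS}. Comparison with the spectral sequences of the
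subgroups $U_i$ shows that $\lambda_1 = \gamma_{23}$ and
$\lambda_2 = \lambda_3 = 0$. But
$d_2(x_1 \otimes \gamma_{23}) = x_1x_2x_3$ is nonzero in $E_2^{3,0}$. This
contradiction shows that $\tau(G) = 7$.
\end{proof}

\begin{remark}
Theorem~\ref{theorem:introMain} does not prescribe the Krull dimension, and
Schafer's result~\cite{Schafer:Gap} shows that further constraints appear if
one tries to do so. I do not know whether Theorem~\ref{theorem:unmixed} has an
analogue for odd~$p$, that is, whether $\omega(G)$ can then equal the Krull
dimension without $\coho{G}$ being Cohen--Macaulay.
\end{remark}

\end{document}
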